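# Toric Codes in High Dimension Attain the Hashing Bound under Depolarizing Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations place the optimal depolarizing threshold of the toric code near 18.9%, the point where the hashing rate vanishes. We prove that toric codes reach this point as their dimension grows. For every depolarizing probability below $0.1892\ldots$ and all large $D$, the code with qubits on the middle-dimensional cells of the $D$-dimensional torus fails with probability exponentially small in its distance. More generally, every Pauli channel of entropy less than one bit is corrected by some hypercubic toric code. Near the bound, neither bit flips nor phase flips can be recovered from their own syndrome, so the two must be decoded together. The proof interleaves them along one direction of the lattice and analyzes the resulting local codes with the polynomial Freiman–Ruzsa theorem.

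**Index Terms:** depolarizing channel, hashing bound, maximum-likelihood decoding, polynomial Freiman–Ruzsa theorem, toric codes.

## I. Introduction

The toric code was introduced by Kitaev [1]. Its threshold was first studied systematically by Dennis, Kitaev, Landahl, and Preskill [2], and a coincidence has accompanied the subject ever since. Random stabilizer codes correct a Pauli channel $\pi$ at every rate below $1-H(\pi)$ [3]. The toric code has local checks and no randomness, yet its numerical thresholds lie very close to the solutions of $H(\pi)=1$. For depolarizing noise, Bombin et al. [4] found $18.9(3)\%$, while the hashing value is
$$p_{\rm hash}=0.1892\ldots,\qquad h(p_{\rm hash})+p_{\rm hash}\log_2 3=1 .$$

It has remained open whether toric codes can be proved to reach this value. We show that they do in the limit of large dimension. Let $\mathrm{TC}(D,k,L)$ be the toric code with qubits on the $k$-cells of $(\mathbb Z/L\mathbb Z)^D$. We say that $\mathrm{TC}(D,k,\cdot)$ *corrects* $\pi$ if its failure probability under optimal decoding, with perfect syndromes, tends to zero as $L\to\infty$. The following statement is a consequence of Theorem 12.

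**Theorem 1.**

1. *For every $p<p_{\rm hash}$ and all sufficiently large $D$, the code $\mathrm{TC}(D,\lfloor D/2\rfloor,\cdot)$ corrects depolarizing noise of probability $p$.*
2. *For every Pauli channel with $H(\pi)<1$, there is an $\alpha\in(0,1)$ such that $\mathrm{TC}(D,\lfloor \alpha D\rfloor,\cdot)$ corrects $\pi$ for all sufficiently large $D$.*

This is an achievability theorem. It does not bound the threshold from above, and it says nothing about $D=2$ or $D=4$.

Existing explanations of the coincidence rest on duality and are not rigorous. Takeda and Nishimori [5] used replicas to predict the hashing value for bit flips in self-dual gauge models. English et al. [6] recently argued that duality constrains the thresholds of a broad class of zero-rate codes. Rigorous lower bounds based on counting clusters [7], [8] are much smaller and deteriorate as the check weight grows. For erasures, Duncan, Kahle, and Schweinhart [9] proved that the middle-dimensional threshold is $1/2$. Other families of sparse quantum codes are known to perform optimally: randomly concatenated codes approach the hashing bound [10], and quantum Tanner codes approach the erasure capacity [11]. Those constructions contain inner codes that can be chosen freely. The toric code has no such freedom.

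### A. Primary Contributions and Overview

The main difficulty is visible in a simple count. In the middle dimension, each of the two syndromes carries about half a bit per qubit. For $p>0.166$, the bit flips alone have entropy $h(2p/3)>1/2$, and so do the phase flips. Thus neither type of error can be recovered first and then used to help with the other.

We avoid this obstruction by processing the two types in alternating slabs. Each step then has side information on only some of its qubits, and we must show that the local code spreads this advantage over the rest. The argument has the following parts.

- Lemma 3 reduces the torus to a code on the subsets of $\{1,\dots,D\}$, with side information on the subsets that contain $1$.
- Lemma 9 shows that this code has vanishing equivocation whenever the counting condition permits it.
- Lemmas 10 and 11 improve the equivocation to $D^{-2}$ per bit.
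- Lemma 8 converts small equivocation into an exponential bound on competing errors.
- Theorem 12 sums this bound over a small family of sets that cover all connected clusters.

Several ideas come from earlier work. Interleaving two chain rules is familiar from Slepian–Wolf coding [12]. Reeves and Pfister [13] compared a code with a nested code of nearly the same rate in order to limit what an additional observation can contribute. We use this comparison together with the EXIT derivative formula [14]. Abbe, Sandon, Shashkov, and Viazovska [15] combined an entropy recursion for Reed–Muller codes with the polynomial Freiman–Ruzsa theorem [16] and a classification of invariant subspaces. Our local codes have many invariant subspaces, so we replace that classification by an extremal argument and James's submodule theorem [17]. Lemma 8 is a Gallager-type bound [18] in the spirit of Samorodnitsky's comparisons with the erasure channel [19]. The last step combines the cluster decomposition of [7] with Sapozhenko's use of dominating sets [20].

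### B. Other Consequences

- The middle-dimensional code attains the hashing bound for every Pauli channel whose bit flips and phase flips have equal entropy, whatever their correlation.
- Bias in the noise can be absorbed by the choice of the cell dimension $k$. No local change of basis is needed.

### C. Open Problems

Does the depolarizing threshold converge to $p_{\rm hash}$, or does degeneracy leave a gain that persists in high dimension? For a fixed ratio $k/D$, can the whole Slepian–Wolf region be achieved? Our sweep gives one point of its dominant face. Finally, the dimensions required by the proof are very large, and it would be useful to know the true rate of convergence.

### D. Notation

Entropies are in bits, $h$ is the binary entropy function, and $[n]=\{1,\dots,n\}$. The optimal error probability for guessing $X$ from $Y$ is $\operatorname{err}(X|Y)$. We write $U_W$ for an independent uniform element of a subspace $W$. Positive constants $c$ and $C$ may change from line to line. They depend only on the channel and on parameters that have been fixed, and never on $D$, $L$, or $n$.

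## II. Toric Codes

### A. Background

A $k$-cell of the torus is a pair $(v,S)$, where $v\in(\mathbb Z/L\mathbb Z)^D$ and $S\subseteq[D]$ has $k$ elements. Its *bottom* vertex is $v$ and its *top* vertex is $v+\mathbf 1_S$. The set $\mathcal E$ of $k$-cells has $\binom DkL^D$ elements. Translations and coordinate permutations act transitively on it.

A Pauli channel is a distribution $\pi$ on $\mathbb F_2^2$, and $(A,B)\sim\pi$ denotes its bit-flip and phase-flip components. The error $Z=(a,b)$ has independent entries $Z_e\sim\pi$ for $e\in\mathcal E$. Its syndrome is $(\delta a,\partial b)$, where
$$(\delta a)(v,R)=\sum_{i\in R}\big[a(v,R\setminus i)+a(v+e_i,R\setminus i)\big],\qquad |R|=k+1,$$
$$(\partial b)(v,R)=\sum_{i\notin R}\big[b(v,R\cup i)+b(v-e_i,R\cup i)\big],\qquad |R|=k-1 .$$

Let $\mathcal N=\ker\delta\times\ker\partial$. A decoder succeeds if its estimate differs from $Z$ by a *stabilizer*, that is, by an element of $\operatorname{im}\delta\times\operatorname{im}\partial$. Every other element of $\mathcal N$ has support of size at least $L^{\min(k,D-k)}$. Indeed, a nontrivial cycle meets each of $L^k$ disjoint translates of some coordinate cocycle, and a nontrivial cocycle meets each of $L^{D-k}$ disjoint translates of some coordinate cycle.

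We will use erasures to express slack in the noise level. To *erase at rate $\lambda$* means to replace each noise symbol by a uniform one, independently with probability $\lambda$, and to announce the affected positions. Let $X$ be uniform on $\mathcal N$, and let $Y^\lambda$ consist of $X$ plus the resulting noise, together with the announcement. Then $H(X|Y^\lambda)$ equals the entropy of that noise given its syndrome and the announcement.

### B. New Observations

Let $\mathcal V(n,j)$ be the space of $\mathbb F_2$-valued functions on the $j$-subsets of $[n]$. Define
$$(dx)(R)=\sum_{i\in R}x(R\setminus i),\qquad \mathcal C(n,j)=\ker d\subseteq\mathcal V(n,j).$$
Thus $\mathcal C(n,j)$ is the cocycle code of a simplex.

Split $x=(x_0,x_1)$ according to whether a set omits or contains $n$. We call these parts *block 0* and *block 1*. Since $dx=(dx_0,\,x_0+dx_1)$ and $d^2=0$,
$$\mathcal C(n,j)=\{(dx_1,x_1):x_1\in\mathcal V(n-1,j-1)\}.\tag{1}$$
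It follows that $\ker d=\operatorname{im}d$ and that the rate is $j/n$. The projection of the code onto block 0 is $\mathcal C(n-1,j)$. Its intersection with block 1 is $\mathcal C(n-1,j-1)$.

**Definition 2.** Attach an independent copy $(A_S,B_S)$ of $(A,B)$ to each $j$-subset $S$ of $[n]$, and erase these pairs at rate $\lambda$. Send a uniform codeword $X\in\mathcal C(n,j)$. The output $Y$ consists of the bits $X_S+A_S$, the erased positions, and the bits $B_S$ for the sets $S$ *that contain $1$*. Put
$$f_{A|B}(n,j,\lambda)=H(X|Y)\Big/\binom nj .$$

Equivalently, $H(X|Y)$ is the entropy of $(A_S)_S$ given its image under $d$ and the side information. The function $f_{A|B}$ is nondecreasing in $\lambda$, and the model is invariant under all permutations of $[n]$ that fix $1$.

**Lemma 3 (Staggered Sweep).** *On the torus,*
$$\frac{H(X|Y^\lambda)}{|\mathcal E|}\le f_{A|B}(D,k,\lambda)+f_{B|A}(D,D-k,\lambda)+\frac{2D}{L}.$$

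*Proof.* Let $(a,b)$ denote the noise after erasure. Group the bit flips by top vertex and the phase flips by bottom vertex:
$$\mathbf a_v(S)=a(v-\mathbf 1_S,S),\qquad \mathbf b_v(S)=b(v,S).$$
Represent coordinates by $0,\dots,L-1$. For $t=0,1,\dots,L-1$ in turn, list all $\mathbf a_v$ with $v_1=t$ and then all $\mathbf b_v$ with $v_1=t$, each in lexicographic order. Apply the chain rule in this order, conditioning throughout on the syndrome and the erased positions.

A fraction at most $D/L$ of the vertices have a zero coordinate. Bound each of their groups by $\binom Dk$ bits. Now let $v$ be any other vertex.

The checks on the $(k+1)$-cells with top vertex $v$ are
$$(d\mathbf a_v)(R)+\sum_{i\in R}\mathbf a_{v-e_i}(R\setminus i).$$
The groups $\mathbf a_{v-e_i}$ occur earlier, so $d\mathbf a_v$ is known. If $1\in S$, then the cell $(v-\mathbf 1_S,S)$ has its bottom vertex in slab $v_1-1$, so its phase flip is also known. Discarding all other conditioning bounds this term by $\binom Dk f_{A|B}(D,k,\lambda)$.

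Similarly, the earlier groups $\mathbf b_{v-e_i}$ and the syndrome determine $\sum_{i\notin R}\mathbf b_v(R\cup i)$ for every $R$. If $1\notin S$, then $(v,S)$ has its top vertex in slab $v_1$, so its bit flip is known. Replacing every set by its complement gives the problem that defines $f_{B|A}(D,D-k,\lambda)$. ∎

## III. Background

### A. Equivocation and Bit Errors

All our channels have the form $x\mapsto(x+Z,S)$. Here $x$ and $Z$ lie in $\mathbb F_2$ or $\mathbb F_2^2$, and the side information $S$ takes finitely many values. We call the channel *informative* if no nonzero translation of $Z$ preserves the law of $(Z,S)$. This holds whenever $H(Z)<1$.

**Lemma 4.** *Fix finitely many informative channels. Let $X$ be any random word with side information $R$. Let $Y^\lambda$ be its observation through independent uses of these channels, erased at rate $\lambda$. For $\lambda<\lambda'$,*
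$$H(X|Y^{\lambda'},R)-H(X|Y^\lambda,R)\ge c\,(\lambda'-\lambda)\sum_e\operatorname{err}(X_e|Y^\lambda,R).$$

*Proof.* See Section VI.

For a bit $X$, we also use $2\operatorname{err}(X|Y)\le H(X|Y)\le h(\operatorname{err}(X|Y))$.

### B. Entropy of Sums

For independent random elements of a finite vector space over $\mathbb F_2$, the Kaimanovich–Vershik inequality states that
$$H(T_1+T_2+T_3)-H(T_1+T_2)\le H(T_1+T_3)-H(T_1).\tag{2}$$
By averaging, it also holds when each variable is conditioned on its own independent side information.

The Ruzsa distance is $d[T;T']=H(T+T')-\frac12H(T)-\frac12H(T')$, evaluated on independent copies. It satisfies the triangle inequality, and
$$H(T+T')-H(T)\le 2d[T;T'].\tag{3}$$
See [16] for these facts and for the following theorem.

**Theorem 5 (Gowers, Green, Manners, and Tao [16]).** *For every random element $T$ of a finite vector space over $\mathbb F_2$, there is a subspace $W$ with $d[T;U_W]\le 11\,d[T;T]$.*

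## IV. Preliminary Results

### A. Sums That Gain Little Entropy

The first lemma lets us verify a statement about arbitrary distributions by testing only subspaces.

**Lemma 6.** *Let $(V,S)$ and $(T,R)$ be independent pairs, where $V$ and $T$ lie in an $\mathbb F_2$-space of dimension at most $N$. Let $\eta>0$ and $\sigma,\rho\ge0$. Suppose that*
$$H(V+T|S,R)-H(V|S)\le\sigma,$$
*and that every subspace $W$ satisfies*
$$H(V+U_W|S)-H(V|S)\ge\eta\dim W-\sigma,$$
$$H(T\bmod W\,|\,R)\ge\eta(\rho-\dim W)-\sigma .$$
*Then $\eta\rho\le(2^m+2)\sigma+92N/m$ for every integer $m\ge1$.*

*Proof.* See Section VI.

### B. Invariant Subspaces That Nearly Split

Write $\mathcal V(n,j)=\mathcal V^+\oplus\mathcal V^-$, where $\mathcal V^+$ is supported on the sets that contain $1$ and $\mathcal V^-$ on the others. Let $\Pi_i$ be the coordinate projection onto the sets that contain $i$. The *defect* of a subspace $K$ is $\dim(K+\Pi_nK)-\dim K$.

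**Lemma 7.** *Let $n\to\infty$ with $j/n\to\beta\in(0,1)\setminus\{\frac12\}$, and put $N=\binom nj$. Suppose that $K\subseteq\mathcal V(n,j)$ is invariant under the permutations fixing $1$ and has defect $o(N)$. Then there is a $K'\in\{0,\mathcal V^+,\mathcal V^-,\mathcal V(n,j)\}$, possibly depending on $n$, with*
$$\dim(K+K')-\dim(K\cap K')=o(N).$$

*Proof.* See Section VI.

### C. A Moment Bound for Competing Errors

Suppose that $\pi$ has full support. For a word $\xi$ with entries in $\mathbb F_2^2$, let $|\xi|$ be the size of its support and put
$$\ell(\xi)=\prod_e\frac{\pi(Z_e+\xi_e)}{\pi(Z_e)}.$$

**Lemma 8.** *Let $\pi$ have full support and $H(\pi)<1$, and let $\lambda\in(0,1)$. There are $s,u\in(0,1)$ and $\theta>1$ such that every additive code $\mathcal K$ over $\mathbb F_2^2$, of any length, satisfies*
$$\mathbb E\Big(\sum_{\xi\in\mathcal K}\theta^{|\xi|}\ell(\xi)^u\Big)^{s}\le 2^{\,sH_\lambda(\mathcal K)} .$$
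*Here $H_\lambda(\mathcal K)$ is the equivocation of a uniform word of $\mathcal K$ under noise $\pi$ erased at rate $\lambda$.*

*Proof.* See Section VI.

## V. Proof of Main Result

In the first two subsections, fix $(A,B)$ and write $f=f_{A|B}$. Put
$$H^+=(1-\lambda)H(A|B)+\lambda,\qquad H^-=(1-\lambda)H(A)+\lambda .$$
For $\beta\in(0,1)$, call $(\beta,\lambda)$ *good* if
$$\beta H^++(1-\beta)H^-<1-\beta.\tag{4}$$
This is an open condition. It says that the rate $\beta$ is below the average capacity. It implies $H(A)<1$, so both channels in Definition 2 are informative.

For a function $g(n,j)$, define
$$\mathsf Ag(n,j)=\Big(1-\frac jn\Big)g(n-1,j)+\frac jn\,g(n-1,j-1).$$
The weights are the relative sizes of the two blocks. We regard $\mathsf A$ as one step of a random walk on pairs $(n,j)$.

### A. The Equivocation Vanishes

**Lemma 9.** *If $(\beta,\lambda)$ is good, $n\to\infty$, and $j/n\to\beta$, then $f(n,j,\lambda)\to0$.*

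*Proof.* Assume first that $\beta\ne\frac12$, and fix $\eta\in(0,\frac12)$. Put $N=\binom nj$ and $\mathcal C=\mathcal C(n,j)$.

*An extremal subspace.* For a subspace $K\subseteq\mathcal V(n,j)$, let $\mathcal I(K)$ be the mutual information when a uniform word of $K$ is sent through the channel of Definition 2. Define
$$\Psi(K)=(1-2\eta)\dim(K\cap\mathcal C)+\eta\dim K-\mathcal I(K),\qquad \mu(n,j)=\frac1N\max_K\Psi(K).$$
We have $0\le\mu\le1$. Evaluating $\Psi$ at $\mathcal C$ gives
$$f(n,j,\lambda)\le\mu(n,j)+\eta.\tag{5}$$

By (2), $\mathcal I$ is submodular on the lattice of subspaces. Also, $\dim(K\cap\mathcal C)$ is supermodular and $\dim K$ is modular. Hence $\Psi$ is supermodular, and the sum of two maximizers is a maximizer. The largest maximizer is therefore invariant under all permutations fixing $1$. From now on, $K$ denotes this subspace.

We next evaluate the four subspaces in Lemma 7. Applying (1) to the element $1$ gives $\mathcal C\cap\mathcal V^-=0$ and $\dim(\mathcal C\cap\mathcal V^+)\le(j/n)^2N$. Condition (4) and $H^+\le H^-$ give $1-H^+>\beta$. Thus, for large $n$, all four subspaces satisfy $\dim(K'\cap\mathcal C)\le\mathcal I(K')$, and so
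$$\Psi(K')\le\eta N.\tag{6}$$

*One step of the recursion.* Let $K_0$ be the projection of $K$ onto block 0, and let $K_1$ be its intersection with block 1. Define $\mathcal C_0$ and $\mathcal C_1$ in the same way. Then $\dim K=\dim K_0+\dim K_1$ and
$$\dim(K\cap\mathcal C)\le\dim(K_0\cap\mathcal C_0)+\dim(K_1\cap\mathcal C_1).$$
For a uniform $X=(X_0,X_1)\in K$, the chain rule gives
$$\mathcal I(K)=\mathcal I(K_0)+\mathcal I(K_1)+I(X_0;Y_1|Y_0).$$
By (1), $\mathcal C_0$ and $\mathcal C_1$ are the codes of the two smaller problems. With $\Psi$ defined for those problems, we obtain
$$\Psi(K)\le\Psi(K_0)+\Psi(K_1)-I(X_0;Y_1|Y_0).$$

Put $\sigma=N(\mathsf A\mu-\mu)(n,j)$. The last inequality shows that $\sigma\ge0$ and $I(X_0;Y_1|Y_0)\le\sigma$. It also shows that each $\Psi(K_i)$ is within $\sigma$ of the maximum for its own problem.

There is a linear map $\tau:K_0\to\mathcal V(n-1,j-1)/K_1$ that sends $x_0$ to the class of any $x_1$ with $(x_0,x_1)\in K$. Its rank $\rho$ equals the defect of $K$. Let $T=\tau X_0$ and $R=Y_0$. Let $V$ be the noise in block 1 reduced modulo $K_1$, and let $S$ be the side information in that block. We verify the three hypotheses of Lemma 6.

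First,
$$H(V+T|S,R)-H(V|S)=I(X_0;Y_1|Y_0)\le\sigma.$$

Second, let $K'\supseteq K_1$ be the preimage of $W$ under the quotient map. Since $\Psi(K')\le\Psi(K_1)+\sigma$,
$$H(V+U_W|S)-H(V|S)=\mathcal I(K')-\mathcal I(K_1)\ge\eta\dim W-\sigma .$$

Third, let $K''=\tau^{-1}(W)$. Its codimension in $K_0$ is some $r\ge\rho-\dim W$. Since $\Psi(K'')\le\Psi(K_0)+\sigma$,
$$r-H(T\bmod W\,|\,R)=\mathcal I(K_0)-\mathcal I(K'')\le(1-\eta)r+\sigma .$$

Lemma 6 now shows that $\sigma=o(N)$ implies $\rho=o(N)$. Adding one dimension to a subspace changes $\Psi$ by at most one. Lemma 7 and (6) therefore give, along any sequence with $j/n\to\beta$,
$$(\mathsf A\mu-\mu)(n,j)\to0\quad\Longrightarrow\quad\limsup\mu(n,j)\le\eta.\tag{7}$$

*Averaging.* Run the random walk for $m=\lfloor\sqrt n\rfloor$ steps. Every state that it can reach has ratio $\beta+o(1)$. The values of $\mu$ form a submartingale in $[0,1]$, so at some time $i<m$ the expectation of $\mathsf A\mu-\mu$ is at most $1/m$. By Markov's inequality and (7), the expectation of $\mu$ at that time is at most $\eta+o(1)$. Hence $\mu(n,j)\le\eta+o(1)$. Now (5) proves the claim, because $\eta$ was arbitrary.

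*The case $\beta=\frac12$.* Choose a good pair $(\beta',\lambda')$ with $\beta'>\frac12$ and $\lambda'>\lambda$, and put $n'=\lfloor j/\beta'\rfloor$. We have shown that $f(n',j,\lambda')\to0$. By Lemma 4, the average bit error in the problem $(n',j,\lambda)$ tends to zero. There are only two orbits of coordinates, and each occupies a fraction bounded away from zero. So every bit error tends to zero.

By (1), restricting $\mathcal C(n,j)$ to the subsets of $[n']$ gives $\mathcal C(n',j)$. Every $j$-set can be moved into $[n']$ by a permutation fixing $1$. Therefore every bit error in the problem $(n,j,\lambda)$ tends to zero, and so does $f(n,j,\lambda)$. ∎

### B. How Fast Does It Vanish?

The cluster argument needs an equivocation somewhat smaller than $1/D$. We obtain it by adding many independent copies of block 0. Their sum magnifies a small residual uncertainty until block 1 must detect it.

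Suppose that $(\beta,0)$ is good. Let the *window* of width $\gamma$ consist of the pairs $(n,j)$ with $|n-D|\le\gamma D$ and $|j-\beta D|\le\gamma D$. Put
$$F(\gamma)=\max\{f(n,j,\gamma):(n,j)\text{ lies in the window of width }\gamma\}.$$
This function is nondecreasing. By Lemma 9 and compactness, we can fix a small $\gamma_0>0$ such that $F(\gamma_0)\to0$ as $D\to\infty$.

**Lemma 10.** *There is an $\epsilon_0>0$ such that the following holds for all large $D$. Let $D^{-2}\le\epsilon\le\epsilon_0$ and $\zeta=\epsilon^{0.05}$. If $2\zeta\le\gamma\le\gamma_0$ and $F(\gamma)\le\epsilon$, then $F(\gamma-2\zeta)\le\epsilon^{1.1}$.*

*Proof.* Put $\lambda=\gamma-\zeta$, and use this erasure rate unless another is indicated. Consider a pair $(n,j)$ that lies, together with its two successors, in the window of width $\gamma$. Put $N=\binom nj$. For a uniform $X\in\mathcal C(n,j)$, define $\Lambda=I(X_0;Y_1|Y_0)/N$. The chain rule gives
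$$f(n,j,\lambda)=\mathsf Af(n,j,\lambda)-\Lambda,\qquad 0\le\Lambda\le\epsilon.\tag{8}$$
We will show that
$$f(n,j,\lambda)\le2\epsilon^{1.15}+\epsilon^{-0.4}\Lambda.\tag{9}$$

*The sum has small entropy.* Let $t=\lceil\epsilon/(\Lambda+\epsilon^3)\rceil$, so that $t\Lambda\le2\epsilon$. Take $t$ independent copies of $(X_0,Y_0)$. Let $\Sigma$ be the sum of their inputs, and let $R$ be the list of their outputs. Choose $\tilde X$ uniformly from $d^{-1}(\Sigma)$, and observe it as $\tilde Y$ through the channel of block 1.

Let $V$ be the image under $d$ of the noise in this observation, and let $S$ be its side information. Repeated use of (2) gives
$$I(\Sigma;\tilde Y|R)=H(V+\Sigma|S,R)-H(V|S)\le t\Lambda N\le2\epsilon N.\tag{10}$$

Given $\Sigma$, the word $\tilde X$ is uniform on a coset of $\mathcal C(n-1,j-1)$. Its equivocation at erasure rate $\gamma$ is then at most $\epsilon N$. Since
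$$I(\tilde X;\tilde Y|R)=I(\Sigma;\tilde Y|R)+I(\tilde X;\tilde Y|\Sigma),$$
raising the erasure rate from $\lambda$ to $\gamma$ lowers $I(\tilde X;\tilde Y|R)$ by at most $3\epsilon N$. By Lemma 4, the average bit error of $\tilde X$ given $(\tilde Y,R)$ is at most $C\epsilon/\zeta=C\epsilon^{0.95}$. Consequently, if $\epsilon_0$ is small,
$$H(\Sigma|R)\le I(\Sigma;\tilde Y|R)+H(\tilde X|\tilde Y,R)\le\epsilon^{0.9}N.\tag{11}$$

*A small sample nearly determines each copy.* Let $J$ contain each coordinate of block 0 independently with probability $\kappa=\epsilon^{0.25}$. Define
$$r_e(J)=\operatorname{err}\big(X_{0,e}\,\big|\,Y_0,X_{0,J\setminus e}\big),\qquad q_e=\mathbb E\min\{1,t\,r_e(J)\}.$$
Reveal all $t$ copies on $J\setminus e$. They remain independent, so the optimal error probability for $\Sigma_e$ is $\frac12[1-(1-2r_e(J))^t]$. Applying the chain rule to $\Sigma_J$ and then adding this conditioning gives
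$$H(\Sigma|R)\ge\kappa\sum_e\mathbb E\big[1-(1-2r_e(J))^t\big]\ge\frac\kappa2\sum_eq_e .$$
The value $q_e$ depends only on whether the set $e$ contains $1$. Hence (11) gives $q_e\le C\epsilon^{0.65}$ for every $e$.

Let $J'$ be the union of three independent copies of $J$. The probability that $tr_e\ge1$ for all three is at most $q_e^3$. Since revealing more coordinates cannot increase $r_e$,
$$\mathbb E\,r_e(J')\le\frac{3q_e}{t}+q_e^3\le C\epsilon^{-0.35}\Lambda+C\epsilon^{1.95}.\tag{12}$$

Now sample all $N$ coordinates at the same density, and again call the sample $J'$. Every coordinate can be moved into block 0 by a symmetry. So (12) also bounds $\mathbb E\operatorname{err}(X_e|Y,X_{J'})$ for every $e$.

Use the decomposition
$$H(X|Y)=\mathbb E\,H(X_{J'}|Y)+\mathbb E\,H(X|Y,X_{J'}).$$
By Lemma 4, the first term is at most $3\kappa N\,h(C\epsilon^{0.95})$. For the second term, apply (12) and the tangent bound $h(x)\le h(\epsilon^2)+2x\log_2(1/\epsilon)$. Together they prove (9) when $\epsilon_0$ is small.

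*Iteration.* Substituting (9) into (8) gives
$$f-2\epsilon^{1.15}\le(1+\epsilon^{0.4})^{-1}\,\mathsf A\big(f-2\epsilon^{1.15}\big).$$
Start in the window of width $\gamma-2\zeta$ and apply this inequality $\lfloor\zeta D\rfloor$ times. The walk stays in the window of width $\gamma$. Since $\zeta D\epsilon^{0.4}=D\epsilon^{0.45}\ge D^{0.1}$, the starting value is at most
$$2\epsilon^{1.15}+\epsilon\exp(-cD^{0.1})\le\epsilon^{1.1}.$$
Monotonicity in the erasure rate completes the proof. ∎

**Lemma 11.** *If $(\beta,0)$ is good, then there is a $\gamma>0$ such that $f(D,j,\gamma)\le D^{-2}$ whenever $D$ is large and $|j-\beta D|\le1$.*

*Proof.* Start from $\epsilon=\max\{F(\gamma_0),D^{-2}\}$ and apply Lemma 10 until the bound falls below $D^{-2}$. The total loss of width is at most $2\sum_{i\ge0}\epsilon^{0.05\cdot1.1^i}$. This tends to zero as $D\to\infty$, so we may take $\gamma=\gamma_0/2$. ∎

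### C. Toric Codes Attain the Hashing Bound

**Theorem 12.** *Let $(A,B)\sim\pi$ and $I=I(A;B)$. Suppose that $\alpha\in(0,1)$ satisfies*
$$H(A)-\alpha I<1-\alpha,\qquad H(B)-(1-\alpha)I<\alpha.\tag{13}$$
*There are $c>0$ and $D_0$ such that, for $D\ge D_0$, $k=\lfloor\alpha D\rfloor$, and $L\ge D^3$, optimal decoding of $\mathrm{TC}(D,k,L)$ fails with probability at most*
$$\binom DkL^D\exp\big(-cL^{\min(k,D-k)}\big).$$

*Proof.* A decoder can add independent noise of its own, update the syndrome, and remove that noise after decoding. Since (13) is open, we may therefore assume that $\pi$ has full support. Adding the two inequalities in (13) gives $H(\pi)<1$.

*Bit equivocation.* The conditions in (13) say that $(\alpha,0)$ is good for $f_{A|B}$ and that $(1-\alpha,0)$ is good for $f_{B|A}$. Lemmas 3 and 11 give a $\gamma>0$ with
$$H(X|Y^\gamma)\le4D^{-2}|\mathcal E|.$$
Put $\lambda=\gamma/2$. Lemma 4, transitivity, and Fano's inequality imply that
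$$H(X_e|Y^\lambda)\le CD^{-2}\log D\qquad\text{for every }e\in\mathcal E.$$

For $\mathcal F\subseteq\mathcal E$, let $\mathcal N_{\mathcal F}$ consist of the words of $\mathcal N$ supported in $\mathcal F$. Then
$$H_\lambda(\mathcal N_{\mathcal F})=H(X_{\mathcal F}|Y^\lambda,X_{\mathcal E\setminus\mathcal F})\le C|\mathcal F|D^{-2}\log D.\tag{14}$$

*Clusters.* It suffices to analyze the decoder that samples $Z'$ from the posterior distribution of $Z$ given the syndrome. Put $\Delta=Z+Z'\in\mathcal N$.

Call two cells adjacent if they lie in a common $(k+1)$-cell or contain a common $(k-1)$-cell. This graph has maximum degree at most $4D^2$. A *cluster* is the restriction of $\Delta$ to a connected component of its support. The cells of any one check are mutually adjacent, so each cluster belongs to $\mathcal N$. If decoding fails, some cluster is not a stabilizer and has size at least $L^{\min(k,D-k)}$.

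Fix $Z$ and a word $\xi\in\mathcal N$. If $\xi$ is a cluster, then $Z'=Z+\xi$ on the support of $\xi$. The injective map $Z'\mapsto Z'+\xi$ preserves the syndrome and divides the probability of such a $Z'$ by $\ell(\xi)$. Therefore
$$\Pr(\xi\text{ is a cluster}\mid Z)\le\ell(\xi).$$

Take $s,u,\theta$ from Lemma 8. We have $\min\{1,x\}\le x^{us}$ and $(\sum x_i)^u\le\sum x_i^u$. Thus, for fixed $\mathcal F$ and $w$,
$$\Pr(\text{some cluster of size }w\text{ lies in }\mathcal F)\le\mathbb E\Big(\sum_{\xi\in\mathcal N_{\mathcal F},\,|\xi|=w}\ell(\xi)^u\Big)^s\le\theta^{-sw}\,2^{\,sH_\lambda(\mathcal N_{\mathcal F})}.\tag{15}$$

*Covering the clusters.* Every cell of a cluster has at least $2\min(k,D-k)$ neighbors in that cluster. Indeed, if its bit-flip entry is nonzero, then each of the $2(D-k)$ checks of $\delta$ containing it contains another cell of the cluster. These cells are distinct because $L\ge3$. If its phase-flip entry is nonzero, the same argument applies to its $2k$ checks of $\partial$.

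A graph on $w$ vertices with minimum degree $d_0$ has a dominating set of size at most $w(1+\ln(d_0+1))/(d_0+1)$ [21, Theorem 1.2.2]. So a cluster of size $w$ has a dominating set of size at most $Cw(\log D)/D$. This set is connected in the third power of the adjacency graph, which has degree $O(D^6)$.

A graph of maximum degree $d_1$ has at most $(ed_1)^m$ connected sets of size $m$ through a given vertex. Hence there are at most
$$|\mathcal E|\exp\big(Cw(\log D)^2/D\big)$$
possible dominating sets. Let $\mathcal F$ be the closed neighborhood of one of them. Then $|\mathcal F|\le CwD\log D$, and (14) gives $H_\lambda(\mathcal N_{\mathcal F})\le Cw(\log D)^2/D$.

Summing (15) over these sets yields
$$\Pr(\text{some cluster has size }w)\le|\mathcal E|\exp\Big(-sw\ln\theta+Cw\frac{(\log D)^2}{D}\Big).$$
The constants $s$ and $\theta$ do not depend on $D$. For large $D$, summing over $w\ge L^{\min(k,D-k)}$ proves the theorem. ∎

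*Proof of Theorem 1.* We have $H(\pi)=H(A)+H(B)-I$. If $H(A)=H(B)$ and $\alpha=\frac12$, each inequality in (13) is equivalent to $H(\pi)<1$. This proves the first part.

In general, $H(\pi)<1$ implies $I<1$, and (13) becomes
$$\frac{H(B)-I}{1-I}<\alpha<\frac{1-H(A)}{1-I}.$$
This is a nonempty subinterval of $(0,1)$, which proves the second part. ∎

## VI. Proofs

### A. Background

*Proof of Lemma 4.* Let $P_g$ be the output law of one channel on input $g$. For a prior $w$, put $P_w=\sum_gw_gP_g$. The laws $P_g$ are distinct and have equal Euclidean norms, so
$$\langle P_g-P_w,P_g\rangle=\tfrac12\sum_{g'}w_{g'}\|P_g-P_{g'}\|_2^2\ge c(1-w_g).$$
The Cauchy–Schwarz and Pinsker inequalities give
$$D(P_g\|P_w)\ge c(1-w_g)^2.\tag{16}$$
Every entry of $w$ other than a largest one is at most $\frac12$. Thus the mutual information $\sum_gw_gD(P_g\|P_w)$ is at least $c(1-\max_gw_g)$.

Let $Y^\nu_{\sim e}$ denote the outputs at all coordinates except $e$, and let $Y_e$ be the unerased output at $e$. The equivocation is affine in each coordinate's erasure probability, so
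$$\frac{d}{d\nu}H(X|Y^\nu,R)=\sum_eI(X_e;Y_e|Y^\nu_{\sim e},R)\ge c\sum_e\operatorname{err}(X_e|Y^\nu_{\sim e},R).$$
For $\nu\ge\lambda$, each error on the right is at least $\operatorname{err}(X_e|Y^\lambda,R)$. Integrate over $[\lambda,\lambda']$. ∎

### B. Preliminary Results

*Proof of Lemma 6.* Let $T_i$ be the sum of $2^i$ independent copies of $T$, and let $R_i$ list their side information. The entropies $H(T_i|R_i)$ are nondecreasing and at most $N$. So there is an $i<m$ with
$$H(T_{i+1}|R_{i+1})-H(T_i|R_i)\le N/m .$$
Let $T^y$ have the law of $T_i$ given $R_i=y$. The left side equals $\mathbb E_{y,y'}d[T^y;T^{y'}]$ for independent $y$ and $y'$.

Choose $y'$ with $\mathbb E_yd[T^y;T^{y'}]\le N/m$. The triangle inequality gives $d[T^{y'};T^{y'}]\le2N/m$. Theorem 5 and another use of the triangle inequality give a subspace $W$ with $\mathbb E_yd[T^y;U_W]\le23N/m$. By (3),
$$H(T_i\bmod W\,|\,R_i)\le\frac{46N}{m},\qquad H(T_i+U_W|R_i)-H(T_i|R_i)\le\frac{46N}{m}.$$

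Adding independent variables cannot lower entropy, so $H(T\bmod W|R)\le46N/m$. The third hypothesis now gives
$$\eta(\rho-\dim W)\le\sigma+46N/m .$$

By (2) and the first hypothesis,
$$H(V+U_W|S)\le H(V+T_i+U_W|S,R_i)\le H(V+T_i|S,R_i)+\frac{46N}{m}\le H(V|S)+2^m\sigma+\frac{46N}{m}.$$
The second hypothesis gives $\eta\dim W\le(2^m+1)\sigma+46N/m$. Add the two bounds. ∎

*Proof of Lemma 7.* We first prove a statement about a single orbit. Let $M\subseteq\mathcal V(n,j)$ be invariant under *all* permutations and have defect $\rho=o(N)$, where $j/n\to\beta\ne\frac12$. We claim that
$$\min\{\dim M,\ N-\dim M\}=o(N).\tag{17}$$
Complementing sets preserves the defect, so assume that $\beta<\frac12$.

Identify sets with squarefree monomials. For $j$ disjoint pairs $(a_i,b_i)$, put $v=\prod_{i}(x_{a_i}+x_{b_i})$. The group-algebra element $\prod_i(1+(a_i\,b_i))$ sends a $j$-set to $v$ if the set meets every pair exactly once, and to zero otherwise. It therefore sends any vector $y$ to $\langle y,v\rangle v$. So either $M$ contains all vectors $v$ of this form or $M^\perp$ does. This is James's argument [17].

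The defect of $M$ is the dimension of its projection onto block 0 minus the dimension of its intersection with that block. Taking orthogonal complements preserves this difference. Hence we may assume that $M$ contains every $v$.

Fix a set $Q$ of $m$ elements. Let $M^*$ be the smallest space containing $M$ that is stable under $\Pi_i$ for all $i\in Q$. The projections commute, and each has defect $\rho$ on $M$. Applying them one at a time gives
$$\dim M^*\le\dim M+2^m\rho .$$
Moreover, $M^*$ is the direct sum, over $P\subseteq Q$, of the projections of $M$ onto the sets $S$ with $S\cap Q=P$.

Fix $P$, and put $r=m-|P|$, $n'=n-m$, and $j'=j-|P|$. In forming $v$, pair each element of $Q$ with an element outside $Q$. This is possible because $2j\le n$. After projecting and removing the factor $x_P$, we obtain every vector
$$x_{c_1}\cdots x_{c_r}\prod_{i=1}^{j'-r}(x_{a_i}+x_{b_i})\tag{18}$$
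whose indices are distinct and lie outside $Q$.

Order monomials by the sum of their indices. A $j'$-set is a leading monomial of a vector (18) whenever all but $r$ of its elements can be matched to distinct smaller nonmembers. Greedy matching succeeds unless some initial segment of $[n]\setminus Q$ contains at least $r+1$ more members than nonmembers. By the reflection principle, exactly $\binom{n'}{j'-r-1}$ sets have such a segment. For large $n$, they form a fraction at most $\omega^{r+1}$ of all $j'$-sets, where $\omega<1$ depends only on $\beta$.

Vectors with distinct leading monomials are independent. Thus $1-\dim M^*/N\le\mathbb E\,\omega^{|Q\setminus S|}$ for a uniform $j$-set $S$. As $n\to\infty$, the right side tends to $(\beta+(1-\beta)\omega)^m$. Letting $m\to\infty$ proves (17).

Now consider $K$. Let $K^\pm=K\cap\mathcal V^\pm$, and let $\bar K^\pm$ be the projections of $K$ onto $\mathcal V^\pm$. Each of these four spaces is invariant under the permutations of $\{2,\dots,n\}$, and each has defect at most that of $K$. By (17), each has either dimension $o(N)$ or codimension $o(N)$ in its ambient space $\mathcal V^\pm$. Also,
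$$\dim\bar K^+-\dim K^+=\dim\bar K^--\dim K^- .$$
Up to $o(N)$, the left side is $0$ or $\beta N$, and the right side is $0$ or $(1-\beta)N$. Since $\beta\ne\frac12$, both sides are $o(N)$. So $K^+\oplus K^-$ has codimension $o(N)$ in $K$, and the lemma follows. ∎

*Proof of Lemma 8.* For one coordinate with noise $z\sim\pi$, put $L_g=\pi(z+g)/\pi(z)$ and $M(g)=\theta^{\mathbf 1[g\ne0]}L_g^u$. Let $M'$ be the function $g\mapsto L_g$ with probability $1-\lambda$, and the constant function $1$ otherwise. Write $\|\Phi\|_s=(\mathbb E\Phi^s)^{1/s}$. We first choose the parameters so that
$$\Big\|\sum_gw_gM(g)\Big\|_s\le\exp\mathbb E\ln\sum_gw_gM'(g)\tag{19}$$
for all nonnegative weights $w$, not all zero.

By homogeneity, assume that $\sum_gw_g=1$. Put $x=1-w_0$ and
$$\phi(w,u)=\mathbb E\ln\sum_gw_gL_g^u .$$
The logarithm of the right side of (19) is $(1-\lambda)\phi(w,1)$. By (16), $\phi(w,1)\le-cx^2$.

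The ratios $L_g$ are bounded above and below, and $L_0=1$. Uniformly for $u\in[\frac12,1]$ and $\theta\in[1,2]$, the variable $\ln\sum_gw_gM(g)$ therefore has absolute value at most $Cx$. Hoeffding's lemma gives
$$\ln\Big\|\sum_gw_gM(g)\Big\|_s\le\phi(w,u)+C(s+\theta-1)x.\tag{20}$$

Next,
$$\partial_u\phi(w,u)=\sum_{g\ne0}w_g\,\mathbb E[L_g^u\ln L_g]+O(x^2).$$
At $u=1$, each expectation is a strictly positive relative entropy. Hence there is an $x_0>0$ such that, for $x\le x_0$ and $u$ close to $1$,
$$\phi(w,u)\le\phi(w,1)-c(1-u)x\le(1-\lambda)\phi(w,1)-c(1-u)x .$$
For $x>x_0$, we have instead
$$\phi(w,u)\le(1-\lambda)\phi(w,1)-c\lambda x_0^2+C(1-u).$$
Fix $u<1$ sufficiently close to $1$. Then $\phi(w,u)\le(1-\lambda)\phi(w,1)-c'x$ for all $w$, with some $c'>0$. Choosing $s>0$ and $\theta-1>0$ small in (20) proves (19).

We now extend (19) to any number of independent coordinates. For nonnegative weights $\omega$ with $\omega(0)>0$, we claim that
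$$\Big\|\sum_\xi\omega(\xi)\prod_eM_e(\xi_e)\Big\|_s\le\exp\mathbb E\ln\sum_\xi\omega(\xi)\prod_eM'_e(\xi_e).\tag{21}$$
Apply (19) to the first coordinate with all others fixed. This produces a geometric mean over $M_1'$. By Hölder's inequality, the $s$-norm of a geometric mean is at most the geometric mean of the $s$-norms. For each value of $M_1'$, apply the induction hypothesis with weights $\sum_{\xi_1}\omega(\xi)M_1'(\xi_1)$. This proves (21).

Finally, let $\omega$ be the indicator of $\mathcal K$. By Bayes' rule, the sum on the right of (21) is the reciprocal of the posterior probability of the transmitted word after erasure at rate $\lambda$. The right side therefore equals $2^{H_\lambda(\mathcal K)}$. ∎
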